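\documentclass[a4paper, reqno, 10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=30mm, a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\w}{\mathbf{w}}
\renewcommand{\theenumi}{\roman{enumi}}

\title{A finitely generated simple amenable sharply 2-transitive group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20B22, 20B07 (primary), and 20F65, 20F67, 43A07 (secondary)}
\begin{document}

\begin{abstract}
We construct infinite sharply $2$-transitive permutation groups that are finitely generated, simple, periodic and amenable, and whose point stabilizers are locally finite. Thus Jordan's splitting theorem does not extend from finite groups to finitely generated amenable groups.
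\end{abstract}

\maketitle

\section{Introduction}

A group $G \leq \sym(\Omega)$ is \emph{sharply $2$-transitive} if it acts regularly on the ordered pairs of distinct points of $\Omega$. Such a group is primitive, and it is said to \emph{split} if it is of affine type, that is, if it has a non-trivial abelian normal subgroup.

Jordan proved that every finite sharply $2$-transitive group splits, and these groups were classified by Zassenhaus (\cite{Za}). Splitting persists for locally finite groups, since Frobenius's Theorem holds for them (see \cite{KW}). Whether it holds for all groups remained open until Rips, Segev and Tent (\cite{RST}) built counterexamples from free products and HNN extensions.

Problem 7.51 of \cite{KN} asks for a description of the primitive groups that have a regular suborbit. When this suborbit is finite and self-paired, and the group is infinite, Smith's extension of the Aschbacher--O'Nan--Scott Theorem (\cite{Sm}) reduces the problem to finitely generated simple groups. Sharply $2$-transitive groups form the opposite extreme, in which the regular suborbit omits just one point. Our main result shows that finitely generated simple groups occur there too, even when one imposes three conditions enjoyed by all locally finite groups: amenability, periodicity, and local finiteness of the point stabilizers. We call a group \emph{cubulated} if it is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex.

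\begin{thm}\label{main}
Let $p$ be an odd prime. Let $G_0$ be a non-elementary cubulated group which is generated by involutions and has no non-trivial finite normal subgroup. Then $G_0$ has an infinite quotient $G \leq \sym(\Omega)$ such that:
\begin{enumerate}
\item $G$ is sharply $2$-transitive on $\Omega$;
\item $G$ is simple, and in particular does not split;
\item $G$ is amenable; and
\item $G$ is periodic, and its point stabilizers are locally finite $p$-groups.
\end{enumerate}
\end{thm}

Some choices of $G_0$ are given in Section~\ref{examples}. We know of no earlier example of an infinite finitely generated amenable sharply $2$-transitive group, split or not.

The group $G$ is a limit of cubulated groups, each with a finite malnormal subgroup $H$ that approximates the point stabilizer. In Section~\ref{stabilizer} we merge double cosets by enlarging $H$. To obtain amenability we choose subgroups $K$ whose coset spaces contain almost invariant finite sets, and in Section~\ref{thinsection} we make such subgroups finite. The difficulty is to keep $H$ malnormal. The subgroup $K$ is so large that typical conjugates of it intersect in infinite groups, and if $a \in H$ normalizes such an intersection then the centralizer of $a$ may grow when the intersection becomes finite. In Section~\ref{folner} we find subgroups $K$ for which this never happens.

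This paper is not the first to construct exotic sharply $2$-transitive groups subject to a finiteness condition. Andr\'e and Guirardel (\cite{AG}) found finitely generated simple examples with property~(T). Amelio (\cite{Am}), building on \cite{AAT}, found non-split examples of bounded exponent, which are not finitely generated. The first infinite finitely generated simple amenable groups are due to Juschenko and Monod (\cite{JM}), and the first periodic ones to Nekrashevych (\cite{Ne}). Amenable limits of hyperbolic groups appear in \cite{OOS}.

Several of our tools are borrowed. The two extensions in Section~\ref{stabilizer} are modelled on \cite{RST}. Lemma~\ref{walls} is a version, allowing torsion, of Wise's construction of walls in small cancellation quotients (\cite{Wi}; see also \cite{FW}). The induction on height in Section~\ref{thinsection} is that of Agol, Groves and Manning (\cite{AGM1}, \cite[Appendix]{Ag}). Section~\ref{folner} uses the canonical retraction of Haglund and Wise (\cite{HW}), Behrend's idea of working on a sphere (\cite{Be}), and random partitions of the kind found in \cite{CCGGP}.

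\section{Quotients of cubulated groups}\label{quotients}

Groups act on the left. A subgroup $P\le G$ is \emph{malnormal} if $P\cap gPg^{-1}=1$ for all $g\notin P$. In this section $G$ is a cubulated group acting on its complex $X$, whose vertices carry the graph metric $d$. After cubical subdivision the hyperplanes have a $G$-invariant co-orientation, and we always assume this. A subgroup with a bounded orbit then fixes a vertex, and an element of infinite order has a geodesic axis (\cite{Ha2}). In metric statements a hyperplane is identified with its carrier. For a set $\cW$ of hyperplanes, $X(\cW)$ is the CAT(0) cube complex obtained by collapsing all edges not dual to members of $\cW$.

For a convex subcomplex $Y$, let $\pi_Y$ be the nearest point projection. Put $d_Y(E)=\operatorname{diam}\pi_Y(E)$ and $d_Y(x,y)=d(\pi_Yx,\pi_Yy)$. The latter counts the hyperplanes that cross $Y$ and separate $x$ from $y$. Hence $\pi_Y$ is $1$-Lipschitz, and $d_Y(Y')=d_{Y'}(Y)$ for convex $Y'$. Fix a constant $c$ that is large compared with the hyperbolicity constant and dimension of $X$. The convex hull of a ball or geodesic lies within $c$ of it. If $d_Y(x,y)\ge c$, then every geodesic from $x$ to $y$ passes within $c$ of $\pi_Yx$ and $\pi_Yy$ and stays within $c$ of $Y$ in between, and
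\begin{equation}\label{gate}
d(x,y)\ \ge\ d(x,Y)+d_Y(x,y)+d(y,Y)-c.
\end{equation}
We use the following known facts.

\begin{itemize}
\item[(F1)] Quasiconvex subgroups of $G$ are separable (\cite{Ag}, \cite{HW}). So for each $R$, every subgroup of finite index contains a normal subgroup $U\lhd G$ of finite index which is \emph{$R$-deep}: its non-trivial elements move every vertex by more than $R$, and distinct $U$-translates of a hyperplane are more than $R$ apart. We may also take $U$ to be \emph{special}. Then, whenever two hyperplanes cross, any two edges at a vertex which are dual to $U$-translates of these hyperplanes span a square.

\item[(F2)] A quasiconvex subgroup $K$ acts cocompactly on a convex subcomplex, called a \emph{core} (\cite{Ha1}). A finite intersection of quasiconvex subgroups is quasiconvex, and it acts cocompactly on any intersection of bounded neighbourhoods of their cores. If $C,C'$ are cores of $K,K'$, then $d_C(gC')$ is bounded as $g$ ranges over the elements with $K\cap gK'g^{-1}$ finite. The \emph{height} of $K$, the largest size of a subset of $G/K$ with infinite pointwise stabilizer, is finite (\cite{GMRS}). Finite subgroups have height $0$.

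\item[(F3)] Let $P_1,\dots,P_k$ be an almost malnormal family of quasiconvex subgroups. There are subgroups $\dot P_i\le P_i$ of finite index such that $G/\langle\!\langle N_1,\dots,N_k\rangle\!\rangle$ is cubulated whenever each $N_i\lhd P_i$ has finite index and lies in $\dot P_i$. This is Wise's Malnormal Special Quotient Theorem (\cite{Wi}, \cite{AGM2}).

\item[(F4)] Suppose $G$ is non-elementary and has no non-trivial finite normal subgroup. Given finitely many quasiconvex subgroups of infinite index, there is an infinite malnormal cyclic subgroup which meets all their conjugates trivially (see \cite{Ol} and \cite{AH}).

\item[(F5)] If $a$ fixes a vertex $o$ and has finite centralizer, then all geodesics $[x,ax]$ pass within a bounded distance of $o$. Indeed, $a$ moves the median of $o,x,ax$ by at most $c$, and $C_G(a)$ acts cocompactly on the set of vertices so moved.
\end{itemize}

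A \emph{filling} consists of a $G$-invariant set of convex subcomplexes $Y$, called \emph{cones} and forming finitely many orbits, together with subgroups $N_Y$ acting cocompactly on them, such that $N_{gY}=gN_Yg^{-1}$. We suppose given $\mu\ge c$ with $d_Y(Y')\le\mu$ for distinct cones, and $T$ such that every non-trivial element of every $N_Y$ moves every vertex by at least $T$. Let $M\lhd G$ be generated by the groups $N_Y$. Constants implied by $O(\mu)$ depend only on $X$, and $T\gg\mu$ means that $T/\mu$ exceeds a constant depending only on $X$.

\begin{thm}[{\cite[\S\S5.1, 5.3, 6.2]{DGO}, \cite[\S6]{Co}}]\label{greendlinger}
If $T\gg\mu$, then $M$ is torsion-free and $G/M$ is hyperbolic. Moreover, for each vertex $x$ and each $m\in M\setminus\{1\}$ there are a cone $Y$ and $n\in N_Y\setminus\{1\}$ with
\[
d(\pi_Yx,\;n\,\pi_Y(mx))=O(\mu). \eqno\qed
\]
\end{thm}

The last assertion is the pointed Greendlinger Lemma of \cite{DGO}, applied to the cone-off of $X$ rescaled by a constant multiple of $1/\mu$, and expressed in terms of projections. It gives $d_Y(x,mx)\ge T-O(\mu)$, and so $d(x,nmx)<d(x,mx)$ by (\ref{gate}).

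For the rest of this section we fix a filling with $T\gg\mu$. A geodesic $\gamma$ in $X$ (possibly a single vertex) is \emph{taut} if it maps to a geodesic in $X/M$. For $z,z'\in\gamma$ we then have $d(z,z')\le d(z,nz')$, so (\ref{gate}) gives
\begin{equation}\label{taut}
d(\pi_Yz,\,n\pi_Yz')\ \ge\ \max\{d_Y(z,z')-c,\ T-d_Y(z,z')\}\ \ge\ T/3
\qquad (n\in N_Y\setminus\{1\}).
\end{equation}
In particular the vertices of $\pi_Y(\gamma)$ lie in distinct $N_Y$-orbits. Therefore $d_Y(\gamma)\le D_0$, where $D_0$ is the largest number of vertices in any $Y/N_Y$.

For $E\subseteq X$, let $M_E$ be generated by those $N_Y$ for which $d_Y(E)>T/100$. We call $E$ \emph{saturated} if $M_E$ preserves $E$.

\begin{lemma}\label{saturated}
Let $E$ be saturated.
\begin{enumerate}
\item If $m\in M$ and some taut geodesic meets both $E$ and $mE$, then $m\in M_E$. Hence, if $E$ is quasiconvex, so is its image in $X/M$.
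\item Suppose $E$ is a core of a quasiconvex subgroup. Let $\gamma$ be a bi-infinite geodesic with $d(\pi_Yz,n\pi_Yz')\ge T/4$ for all $z,z'\in\gamma$, all cones $Y$ and all $n\in N_Y\setminus\{1\}$. If $\gamma$ lies in a bounded neighbourhood of $ME$, then it lies within $c$ of $mE$ for a single $m\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0\in E$ and $e_1\in mE$, where $m\in M\setminus M_E$. Choose $m$ in its coset $mM_E$ so as to minimize $d(e_0,me_0)$, and take $Y$ and $n$ from Theorem~\ref{greendlinger}. By minimality $n\notin mM_Em^{-1}=M_{mE}$. Hence $d_Y(mE)\le T/100$, and
\begin{equation}\label{short}
d(\pi_Ye_0,\,n\pi_Ye_1)\le T/50.
\end{equation}
Together with (\ref{taut}), this proves (i).

For (ii), note that again $d_Y(\gamma)\le D_0$ for all cones. Let $\gamma$ lie within $D$ of $ME$. Take $z_0,z_1\in\gamma$ very far apart, and let $e_i\in ME$ be nearest to $z_i$, so that $[z_i,e_i]$ is taut. Suppose that no translate of $E$ under $M$ contains both $e_0$ and $e_1$. Then (\ref{short}) holds for some $Y$ and $n\ne1$. The points $z_0,z_1$ cannot both be within $D+c$ of $Y$, so by symmetry we may assume $d_Y(z_1,e_1)<c$. Thus $d(\pi_Ye_0,n\pi_Yz_1)\le T/40$. The hypothesis on $\gamma$ now gives $d_Y(z_0,e_0)\ge T/5$, and (\ref{taut}) for $[z_0,e_0]$ gives $d_Y(z_0,z_1)\ge T/5$. So some $z_0'\in\gamma$ is within $c$ of $\pi_Yz_1$. We have $d(z_0,z_0')\le D+D_0+2c$, and by (\ref{gate}),
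\[
d(z_0',n^{-1}e_0)\le c+T/40+d(e_0,Y)<d(z_0,e_0).
\]
Replace $z_0$ by $z_0'$ and repeat. After at most $2D$ replacements both points are within $D$ of one translate. Hence every finite segment of $\gamma$ lies within $c$ of a translate. Only finitely many translates meet a given ball, and (ii) follows.
\end{proof}

\begin{lemma}\label{malnormal}
Let a malnormal subgroup $P$ act cocompactly on a convex subcomplex $Z$. If $Z$ is a cone, assume $P=\stab(Z)$; if not, put $N_Z=1$. Suppose that for every cone $Y\ne Z$ we have $d_Y(Z)\le\mu$ and $P\cap\stab(Y)=1$.
\begin{enumerate}
\item Let $\gamma$ be a shortest path from $Z$ to some vertex, and let $a\in P\setminus\{1\}$. No cone $Y\ne Z$ has both $d_Y(\gamma)>T/100$ and $d_Y(a\gamma)>T/100$.
\item We have $P\cap M=N_Z$, and $PM/M$ is malnormal in $G/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d_Y(\gamma)>T/100$, then $\gamma$ runs within $c$ of $Y$ along a segment of length $T/100-O(\mu)$. Since $d_Y(Z)\le\mu$, this segment starts at time $d(Z,Y)+O(\mu)$. If also $d_Y(a\gamma)>T/100$, then the same holds for $a^{-1}Y$, and $d(Z,a^{-1}Y)=d(Z,Y)$. So $d_Y(a^{-1}Y)>\mu$, whence $a\in\stab(Y)$. This proves (i).

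The set $Z$ is saturated and $M_Z\le N_Z$, so $P\cap M=N_Z$ by Lemma~\ref{saturated}(i). Now suppose that $a\in P\setminus M$ and $b\in gPg^{-1}$, and that $m=ab^{-1}$ lies in $M$. We must show that $g\in MP$. Changing $g$ within $Mg$, we may assume that $d(Z,gZ)$ is least possible. A shortest path $\gamma$ from $z\in Z$ to $z'\in gZ$ is then taut. Choose $a$ and $b$ within $N_Za$ and $bN_{gZ}$ so as to minimize $d(z',mz')$.

If $m\neq1$, apply Theorem~\ref{greendlinger} at $z'$. By minimality $Y$ is neither $Z$ nor $agZ$. Since $mz'$ and $az'$ lie in $agZ$, we get $d(\pi_Yz',n\pi_Y(az'))=O(\mu)$. Also $d_Y(z,az)\le\mu$. By (i), one of $d_Y(z,z')$ and $d_Y(az,az')$ is at most $T/100$, and this contradicts (\ref{taut}) for $a\gamma$ or for $\gamma$. So $m=1$, and $g\in P$ by malnormality.
\end{proof}

We shall need quotients in which a given subgroup has odd order, and (F3) does not supply these. The following criterion does.

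\begin{lemma}\label{walls}
Let $\mu\ll\ell_1\ll\ell_2\ll L\le T$, and suppose that $d_Y(W)\le\mu$ for all cones $Y$ and hyperplanes $W$. Suppose that the hyperplanes crossing each cone $Y$ are partitioned, $G$-equivariantly, into $N_Y$-invariant classes called \emph{cuts}, such that:
\begin{itemize}
\item[(W1)] distinct members of a cut meet $Y$ in sets at distance at least $L$;
\item[(W2)] for $y\in Y$ and $n\in N_Y$, an even number of members of each cut separate $y$ from $ny$; and
\item[(W3)] if $y,y'\in Y$ and $d(y,N_Yy')\ge\ell_2$, then some cut has an odd number of members separating $y$ from $y'$, and all its members meet $Y$ at distance at least $\ell_1$ from $y$ and $y'$.
\end{itemize}
Then $G/M$ is cubulated.
\end{lemma}

\begin{proof}
The cuts generate an equivalence relation on hyperplanes, whose classes we call \emph{walls}. For a wall $\w$, let $|\w|$ be the union of its hyperplanes and of the cones they cross. Any two members of $\w$ are joined by a chain $W_0,Y_1,W_1,\dots,Y_k,W_k$, in which $W_{i-1}\ne W_i$ lie in one cut of $Y_i$, and $Y_i\ne Y_{i+1}$. We allow a chain to be prolonged at either end by a further cone.

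We claim that every term after $Y_i$ projects into $Y_i$ within $\mu+c$ of $W_i\cap Y_i$. This is clear for $W_i$, and for $Y_{i+1}$ because it meets $W_i$. Let $x$ lie in a later term and put $x'=\pi_{Y_i}x$. By downward induction and (W1), we have $d_{Y_{i+1}}(x,x')\ge L-O(\mu)$. So $[x,x']$ passes within $c$ of $Y_{i+1}$. All of $[x,x']$ projects to $x'$, and the claim follows.

By the claim and its mirror image, a geodesic between the ends of a chain passes within $O(\mu)$ of $W_{i-1}\cap Y_i$ and of $W_i\cap Y_i$, for each $i$ in turn. Thus $|\w|$ is quasiconvex. A subsegment of length $L/2$ follows at most three terms of the chain, so $d_Y(|\w|)=O(\mu)$ for every cone $Y$ not crossed by $\w$. If $\w$ does cross $Y$, then $N_Y$ preserves $\w$. Hence $|\w|$ is saturated, and $M_{|\w|}$ preserves $\w$. By Lemma~\ref{saturated}(i), the image of $|\w|$ in $X/M$ is quasiconvex, and at most one $M$-translate of $\w$ crosses any taut geodesic.

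Count modulo $2$ the hyperplanes of $M\w$ that separate $x$ from $mx$. This defines a homomorphism $M\to\Z/2$ which does not depend on $x$, and it is trivial by (W2). So $M\w$ divides the vertices of $X/M$ into two sides. These partitions form finitely many orbits, and the stabilizer of $\w$ acts cocompactly on the image of $|\w|$, which is connected and quasiconvex. By \cite{Sa} and \cite{HrW}, the hyperbolic group $G/M$ acts cocompactly on the dual CAT(0) cube complex. It acts properly provided that the number of walls crossing a taut geodesic $\gamma=[x,y]$ an odd number of times tends to infinity with $d(x,y)$. We assign such a wall to each hyperplane $W$ crossing $\gamma$.

Suppose first that $d_Y(x,y)<2\ell_2$ for every cone $Y$ crossed by $W$. Then no other member $W'$ of the wall of $W$ crosses $\gamma$. For otherwise the first cone $Y_1$ of a chain from $W$ to $W'$ would satisfy $d_{Y_1}(x,y)\ge L-O(\mu)$. We assign to $W$ its own wall.

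Suppose instead that $W$ crosses a cone $Y$ with $d_Y(x,y)\ge2\ell_2$. By (\ref{taut}) we may apply (W3) to $\pi_Yx$ and $\pi_Yy$. Assign to $W$ the wall $\w$ containing the resulting cut. By the claim, the members of $\w$ outside this cut do not cross $Y$, and they project within $\mu+c$ of the cut. Now a hyperplane that crosses $\gamma$ but not $Y$ separates $x$ or $y$ from $Y$, and so its projection contains $\pi_Yx$ or $\pi_Yy$. Hence only members of the cut cross $\gamma$, and $\w$ crosses $\gamma$ an odd number of times. These crossings project far from $\pi_Yx$ and $\pi_Yy$, so they occur within $O(\mu)$ of $Y$.

Each vertex is within $O(\mu)$ of boundedly many cones, and at most $D_0$ hyperplanes cross both $\gamma$ and a given cone. So the assignment has fibres of bounded size.
\end{proof}

\section{The point stabilizer}\label{stabilizer}

Fix an odd prime $p$. A triple $(G,H,t)$ is \emph{admissible} if $G$ is a non-elementary cubulated group with no non-trivial finite normal subgroup, $H$ is a finite malnormal $p$-subgroup (possibly trivial), and $t$ is an involution. An \emph{admissible quotient} is an admissible triple $(\bar G,\bar H,\bar t)$, together with a surjection $G\to\bar G$ which has torsion-free kernel, maps $H$ into $\bar H$, and maps $t$ to $\bar t$.

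If a group contains an involution and an infinite malnormal cyclic subgroup, then it is non-elementary and has no non-trivial finite normal subgroup. We shall always check these two conditions in this way, by applying Lemma~\ref{malnormal} to a cyclic subgroup supplied by (F4).

\begin{prop}\label{merge}
Let $(G,H,t)$ be admissible and let $g\in G\setminus(H\cup HtH)$. There is an admissible quotient in which $\bar H\ne1$ and $\bar g\in\bar H\bar t\bar H$.
\end{prop}

\begin{proof}
If $HgH=Hg^{-1}H$, then $(ga)^2\in H$ for some $a\in H$. Since $ga\notin H$ commutes with $(ga)^2$, malnormality gives $(ga)^2=1$. So in this case we may assume that $g$ is an involution. Define
\[
G^+=\begin{cases}
\langle G,h\mid hth^{-1}=g\rangle & \text{if $g$ is an involution},\\
\langle G,h\mid (gh)^2=1\rangle=G*\langle gh\rangle & \text{if } HgH\ne Hg^{-1}H,
\end{cases}
\]
and put $P=\langle H,h\rangle$. We construct a quotient $\bar G$ of $G^+$, with torsion-free kernel, onto which $G$ surjects, and for which the image $\bar H\neq1$ of $P$ gives an admissible triple. In the first case this proves the proposition. In the second case it places an involution in $\bar H\bar g\bar H$, and we then apply the first case if necessary.

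\smallskip\noindent\emph{The subgroup $P$.} The group $G^+$ acts vertex-transitively on a tree $\cT$ with a vertex $v$ whose stabilizer is $G$, and the edge $[v,hv]$ has stabilizer of order $2$. Let $\cT_P$ be the union of the $P$-translates of this edge. In the first case, the edges at $v$ correspond to $G/\langle g\rangle\sqcup G/\langle t\rangle$, and the edges $[v,ah^{\pm1}v]$ with $a\in H$ correspond to the cosets $a\langle g\rangle$ and $a\langle t\rangle$. In the second case, the edges at $v$ correspond to $G$, and these particular edges to $Hg^{-1}\cup H$. Either way these $2|H|$ edges are distinct, so $P=H*\langle h\rangle\cong H*\Z$ acts properly on $\cT_P$.

Every translate of $\cT_P$ through $v$ has the form $y\cT_P$ with $y\in G$. Let $y\notin H$. The edges at $v$ common to $\cT_P$ and $y\cT_P$ correspond to the expressions $y=aga'$ and $y=ag'a'$ with $a,a'\in H$, where $g'=t$ in the first case and $g'=g^{-1}$ in the second. There is at most one such expression, because $H$ is malnormal and $HgH\ne Hg'H$. Hence, for $y\in G^+\setminus P$, the trees $\cT_P$ and $y\cT_P$ share at most one edge. It follows that $P\cap yPy^{-1}$ is finite, and so has odd order. Were it non-trivial it would fix no edge, so the two trees would meet in a single vertex, contrary to the malnormality of $H$ in $G$. Thus $P$ is malnormal in $G^+$.

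Let $G$ act on $X$. After collapsing the finitely many hyperplanes with finite orbit, we may assume that all hyperplane stabilizers have infinite index. Replace the vertices of $\cT$ equivariantly by copies of $X$, and let $Z$ be the convex hull of a $P$-orbit of vertices. It is a tree of finite pieces lying over $\cT_P$, and $\stab(Z)=P$. Subdivide once, and call the result $X^+$; each old hyperplane is replaced by two \emph{twins}. The hyperbolic group $G^+$ acts properly and cocompactly on $X^+$. Hyperplanes, and translates of $Z$ other than $Z$, have uniformly bounded projections to $Z$.

\smallskip\noindent\emph{The filling.} By (F4), choose $u,u_1,u_2\in G$ generating pairwise non-conjugate infinite malnormal cyclic subgroups, each meeting all hyperplane stabilizers trivially. These properties persist in $G^+$, because edge stabilizers in $\cT$ are finite. Fix a large integer $q$, and for large $n$ put
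\[
r=h\prod_{j=n}^{2n}u_1^{qj}u_2^{qj}.
\]
Let $Z_r$ be the convex hull of an axis of $r$. This is a standard small cancellation word (compare \cite{Ol}). Its axis stays within a distance independent of $n$ of a broken path, whose pieces run along translates of the axes of $u_1$ and $u_2$, and distinct such translates have bounded overlap. Suppose that this path and its translate by $x$ stay close along a sufficiently large multiple of $n$. Then several consecutive pieces of the two paths lie on the same axes, and have the same lengths up to a bounded error. As $q$ is large, their indices $j$ agree. So, after multiplication by powers of $r$, the element $x$ stabilizes two different axes, and is trivial. Hence $\stab(Z_r)=\langle r\rangle$, and the other translates of $Z_r$ have projections to $Z_r$ of diameter $O(n)$. So do the hyperplanes, the translates of $Z$, and the translates of a core of $\langle u\rangle$, since all of these have bounded overlap with the axes of $u_1$ and $u_2$. The translation length of $r$ has order $n^2$.

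The group $P\cong H*\Z$ is residually a finite $p$-group. Choose $N_0\lhd P$ of $p$-power index whose non-trivial elements move every vertex by at least $n^2$, and put $N=[N_0,N_0]N_0^p$. Take as cones the translates of $Z$ and $Z_r$, with $N_Z=N$ and $N_{Z_r}=\langle r\rangle$. This is a filling with $\mu=O(n)$ and with $T$ of order $n^2$. Let $\bar G=G^+/M$. Since $r\in hG\cap M$, the group $G$ surjects onto $\bar G$. By Lemma~\ref{malnormal}, the images of $P$ and $\langle u\rangle$ are malnormal, and they are isomorphic to the non-trivial finite $p$-group $P/N$ and to $\Z$.

\smallskip\noindent\emph{The cuts.} It remains to apply Lemma~\ref{walls}. Take $\ell_1=n^{5/4}$, $\ell_2=n^{3/2}$ and $L=n^{7/4}$.

The hyperplanes crossing $Z_r$ are the successive hyperplanes $W_i$ $(i\in\Z)$ crossing the axis. Because $X^+$ is a subdivision, the translation length of $r$ is even, say $2k$. The cuts are the classes of indices modulo $k$. Conditions (W1) and (W2) are immediate. For (W3), project $y$ and $y'$ to the circle formed by the axis modulo $r$, and take the cut through the midpoint of the shorter arc between them.

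For $Z$, let $\cU$ be an $N_0$-orbit of old hyperplanes crossing $Z$, co-oriented $N_0$-invariantly. Its members meet $Z$ in bounded sets at distance at least $n^2-O(1)$ from each other. Counting signed crossings of their twins defines an $N$-invariant map $\phi_{\cU}$ from $Z$ to the cycle $\Z/2p$. A cut consists of the twins lying over a pair of opposite edges of this cycle. This is $P$-equivariant, since $\phi_\cU$ is canonical up to a symmetry of the cycle. The two twins of a hyperplane lie over adjacent edges, so (W1) holds. Also (W2) holds, by the invariance of $\phi_\cU$.

For (W3), project a path from $y$ to $y'$ to a $1$-chain with coefficients in $\Z/p$ in the graph $\cT_P/N_0$, whose girth is at least a constant times $n^2$. Suppose that this chain is non-zero on an edge further than $\ell_1+1$ from the images of $y$ and $y'$. For the corresponding orbit $\cU$ we have $\phi_\cU(y)\ne\phi_\cU(y')$, and a pair of opposite edges separating these values gives the required cut. If there is no such edge, then the chain is supported in a forest, and so equals the chain of a path of length $O(\ell_1)$. Since $N$ is the kernel of $N_0\to H_1(\cT_P/N_0;\Z/p)$, this gives $d(y,Ny')=O(\ell_1)<\ell_2$. Hence $\bar G$ is cubulated.
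\end{proof}

\section{Thin subgroups}\label{thinsection}

Let $(G,H,t)$ be admissible, with $H\ne1$. We call a quasiconvex subgroup $K\le G$ \emph{thin} if
\[
\bigcap_{a\in A}(ag)K(ag)^{-1}
\]
is finite for every $g\in G$ and every subgroup $A\le H$ of order $p$. A thin subgroup has infinite index. Note that each such $A$ has finite centralizer, since $C_G(A)\le H$.

\begin{prop}\label{finite}
If $K$ is thin, then there is an admissible quotient in which the image of $K$ is finite.
\end{prop}

\begin{proof}
Let $K$ have height $k\ge1$ and core $C$. By induction, it suffices to find an admissible quotient in which the image $\bar K$ is thin and has smaller height.

Consider the $k$-element subsets $\Sigma\subseteq G/K$ whose pointwise stabilizer $I_\Sigma$ is infinite, and let $P_\Sigma$ be the setwise stabilizer. The cores $gC$ with $gK\in\Sigma$ all pass within $c$ of a common vertex, so these subsets form finitely many orbits. By the maximality of $k$, the group $P_\Sigma$ has finite intersection with $gKg^{-1}$ if $gK\notin\Sigma$, and with $P_{\Sigma'}$ if $\Sigma'\ne\Sigma$. So representatives of the groups $P_\Sigma$ form an almost malnormal family of quasiconvex subgroups of infinite index. Thinness gives $H\cap P_\Sigma=1$.

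Choose cores $Y_\Sigma$ for the groups $P_\Sigma$ equivariantly, a vertex $o$ fixed by $H$, and a subgroup $\langle u\rangle$ as in (F4) for this family. By (F2) and (F5) there is a number $\mu$ which bounds the projections to $Y_\Sigma$ of the other $Y_{\Sigma'}$, of a core of $\langle u\rangle$, and of those $gC$ with $gK\notin\Sigma$, and which also bounds $d(o,[x,ax])$ for all $x$ and all $a\in H\setminus\{1\}$. Take the $Y_\Sigma$ as cones, with $N_{Y_\Sigma}=U\cap P_\Sigma$, where $U$ is $T$-deep and $T\gg\mu$. By separability we may choose $U$ so that $U\cap P_\Sigma$ lies in $I_\Sigma$ and in the subgroup given by (F3). Then $\bar G=G/M$ is cubulated. Applying Lemma~\ref{malnormal} to $H$ (with $Z=\{o\}$) and to $\langle u\rangle$, we see that $\bar G$ and the image $\bar H$ of $H$ give an admissible quotient.

Each $gC$ is saturated, with $M_{gC}\le gKg^{-1}$, and the same is true of its $O(\mu)$-neighbourhoods. So $\bar K$ is quasiconvex by Lemma~\ref{saturated}(i).

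Suppose that $k$ distinct cosets $\bar g_i\bar K$ have infinite pointwise stabilizer. Some bi-infinite geodesic of $X/M$ then stays at bounded distance from the image of each $g_iC$. Lift it to a taut geodesic $\gamma$. By Lemma~\ref{saturated}(ii), we can choose the representatives $g_i$ so that $\gamma$ lies within $c$ of each $g_iC$. By (F2), the cosets $g_iK$ form one of our sets $\Sigma$, and $\gamma$ lies in a bounded neighbourhood of $Y_\Sigma$. This contradicts $d_{Y_\Sigma}(\gamma)\le D_0$. So $\bar K$ has height less than $k$.

Finally, suppose that thinness fails for $\bar K$, for some $\bar g$ and $A=\langle a\rangle$. There is then a taut ray $\rho$ from $o$ which stays at bounded distance from $MbgC$ for every $b\in A$. The same holds for $a\rho$. By the choice of $\mu$, there is a bi-infinite geodesic $\gamma$ at Hausdorff distance $O(\mu)$ from $\rho\cup a\rho$. For each cone $Y$, Lemma~\ref{malnormal}(i) shows that $d_Y(\rho)$ or $d_Y(a\rho)$ is at most $T/100$. Applying (\ref{taut}) to the other ray, we see that $\gamma$ satisfies the hypothesis of Lemma~\ref{saturated}(ii). So for each $b\in A$ there is $m_b\in M$ such that $\gamma$ lies within $c$ of $m_bbgC$. Changing $g$ within $Mg$, we may assume that $m_1=1$. Now $gC$ passes within $O(\mu)$ of $o$, and therefore so does $bgC$. Since $m_bbgC$ does too, Lemma~\ref{saturated}(i), applied to a neighbourhood of $bgC$, gives $m_bbgC=bgC$. Thus $\gamma$ lies within $c$ of every $bgC$. By (F2), this contradicts the thinness of $K$.
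\end{proof}

\section{Almost invariant sets}\label{folner}

In this section we find thin subgroups whose coset spaces contain almost invariant finite sets. We cut $X$ along a sparse random set of hyperplanes, chosen so that every piece invariant under a given group of order $p$ is finite. The Euclidean input is the following lemma, in which it is essential that $D$ does not depend on the dimension.

\begin{lemma}\label{shell}
For each $\varepsilon>0$ there is an integer $D$ with the following property. Every lattice $\cL$ in a Euclidean space of dimension $n\ge2$ has a random partition, taking finitely many values, such that:
\begin{enumerate}
\item its law is invariant under all isometries preserving $\cL$;
\item two points at distance $1$ are separated with probability at most $\varepsilon$; and
\item each part lies in a shell $\{x:\rho^2-D\le|x-z|^2\le\rho^2\}$, for some $z$ and $\rho$.
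\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a large integer, put $D=2\lambda^2$ and $\rho^2=\lambda^2n$, and let $F$ be the shell centred at $0$. Let $x$ be uniformly distributed in the ball of radius $\rho$. The variable $\rho^2-|x|^2$ has density at most $1/(2\lambda^2)$, and $x\in F$ with probability $1-(1-2/n)^{n/2}>1/2$. For a unit vector $e$, the mean of $\langle x,e\rangle^2$ is at most $\lambda^2$. So $|x+e|^2$ differs from $|x|^2$ by more than $3\lambda^{3/2}$ with probability at most $1/\lambda$. Hence the probability that $x\in F$ and $x+e\notin F$ is at most $\lambda^{-1}+3\lambda^{-1/2}$. Choose $\lambda$ so that $F\mathbin{\triangle}(F+e)$ has less than $\varepsilon$ times the volume of $F$, whatever the value of $n$.

Take large integers $k$ and $k'$. Order the finite set $k^{-1}\cL/k'\cL$ uniformly at random, and assign each $x\in\cL$ to the earliest $z\in k^{-1}\cL$ with $x\in z+F$. Two points at distance $1$ are separated only if the earliest shell containing one of them fails to contain both. For large $k$ this has probability less than $\varepsilon$.
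\end{proof}

Until the end of the proof of Proposition~\ref{barrier}, let $G$ be any cubulated group acting on $X$. Let $A\le G$ have order $p$ and finite centralizer, and let $o$ be a vertex fixed by $A$. A \emph{cell} of a set $\omega$ of hyperplanes is a maximal set of vertices no two of which are separated by a member of $\omega$. Cells are convex. Write $V(\omega)$ for the cell of $A\omega=\bigcup_{a\in A}a\omega$ that contains $o$. It is $A$-invariant.

A \emph{barrier} is a random set $\omega$ of hyperplanes which takes finitely many values and has a $G$-invariant law. Its \emph{density} is the largest probability with which it contains a given hyperplane. Its \emph{exponent} is
\[
\theta(\omega)=\limsup_{n\to\infty}\frac1n\log\max|V(\omega)\cap B(x,n)|,
\]
where the maximum is over all vertices $x$ and all values of $\omega$. Projecting $x$, we may restrict to $x\in V(\omega)$.

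Suppose that the law of $\omega$ is invariant only under a subgroup $J$ of finite index. The union of independent copies of $g\omega$, over representatives $g$ of $G/J$, is then a barrier containing a copy of $\omega$, and its density is at most $|G:J|$ times that of $\omega$. We call it the \emph{induced} barrier.

\begin{lemma}\label{halving}
Let $\omega$ be a barrier and let $\varepsilon>0$. There is an independent barrier $\omega'$, of density at most $\varepsilon$, such that
\[
\theta(\omega\cup\omega')\le\tfrac12\theta(\omega)+\varepsilon.
\]
Moreover, there are a subgroup $J\ge A$ of finite index and a $J$-invariant set $\cW$ of hyperplanes, such that $X\to X(\cW)$ has bounded fibres and each member of $\cW$ is dual to only finitely many edges of each $V(\omega')$.
\end{lemma}

\begin{proof}
\emph{Folding $X$ along the conjugates of $A$.} By (F5) and hyperbolicity, there is $r$ such that no path made of five geodesics avoiding $B(o,r)$ joins a vertex $x$ to $ax$, for any $a\in A\setminus\{1\}$. Let $k$ be the number of hyperplanes meeting $B(o,r)$. Take an $R$-deep subgroup $U$, where $R$ is large and will be specified later, and put $J=UA$. Let $\cW$ consist of all hyperplanes other than the $U$-translates of those $k$, and put $X'=X(\cW)$. The map $X\to X'$ changes distances up to $R$ by at most $k$, and its fibres have diameter at most $k$. The images of the points of $Jo$ are called \emph{apices}.

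The image of $o$ has stabilizer $A$ in $J$. The vertices of its link are members of $\cW$, which avoid $B(o,r)$, and adjacent vertices are crossing hyperplanes. By the choice of $r$, each $a\in A\setminus\{1\}$ moves each vertex of the link by at least $5$. So the quotient of the link by $A$ is a flag complex, and its cycles of length $4$ lift to cycles.

In the quotient complex of groups $X'/J$, replace the local group $A$ at the apex by the trivial group. The result is non-positively curved, so it is developable (\cite[II.12, III.$\mathcal C$.4]{BH}). Thus, if $N$ is the normal closure of $A$ in $J$, then $\bar X=X'/N$ is a CAT(0) cube complex on which $\Lambda=J/N$ acts properly and cocompactly. Away from the apices, $N$ acts freely and $X'\to\bar X$ is a local isomorphism. Each hyperplane of $X'$ therefore covers a hyperplane of $\bar X$, and so maps to it isomorphically. We write $x\mapsto\bar x$ for the map $X\to\bar X$.

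An isometrically embedded $j\times j$ square grid in $\bar X$ lifts to $X'$, because $4$-cycles in links lift. It yields two families of $j$ hyperplanes of $X$, with each member of one crossing each member of the other. So $j$ is bounded in terms of $X$, and it follows that $\bar X$ is hyperbolic with a constant independent of $R$ (see \cite{CDEHV} and \cite{Hg}). Let $\delta$, independent of $R$, bound the distance between simultaneous points on two geodesics of $\bar X$ with the same endpoints. The group $\Lambda$ is cubulated, so (F1) applies to it.

\smallskip\noindent\emph{The barrier.} Let $\zeta$ be a primitive $p$-th root of unity, and let $\sigma:J\to\langle\zeta\rangle$ be a homomorphism with kernel $U$. For $W\in\cW$, the group $\stab_J(W)$ maps isomorphically onto the stabilizer of $\bar W$ in $\Lambda$. By separability we can choose a $1$-deep subgroup $\Lambda_1\lhd\Lambda$ whose preimage $J_1$ satisfies $\stab_{J_1}(W)\le U$ for all $W\in\cW$. Note that $A\le N\le J_1$. Let $m$ be the number of $J_1$-orbits in $\cW$. No two members of one orbit cross. Let $D$ be given by Lemma~\ref{shell} for $\varepsilon/|G:J_1|$, and then choose an $(mD+1)$-deep subgroup $\Lambda_2\le\Lambda_1$.

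Give $\Z[\zeta]$ the Euclidean norm whose square is the mean of the squared absolute values of the complex embeddings. Multiplication by $\zeta$ is an isometry, roots of unity have norm $1$, and non-zero elements have norm at least $1$. Fix a $J_1$-orbit $\cU=J_1W_0\subseteq\cW$. Let $\cL$ be the orthogonal sum of copies $\Z[\zeta]e_{[\bar W]}$ of this lattice, one for each $\Lambda_2$-orbit $[\bar W]$ with $W\in\cU$. For $g\in J_1$, label $gW_0$ by $\sigma(g)e_{[g\bar W_0]}$; this is well defined by the choice of $J_1$. Let $\beta(x)\in\cL$ be the signed sum of the labels of the members of $\cU$ that separate $o$ from $x$. Then $\beta$ is equivariant for an action of $J_1$ on $\cL$ by affine isometries, and
\[
\beta(ax)=\sigma(a)\beta(x)\qquad(a\in A).
\]
Since no two members of $\cU$ cross, $\beta$ is constant on each side of the carrier of any $W\in\cU$, and the two values are at distance $1$. Select $W$ if the random partition of Lemma~\ref{shell} separates these values. Do this independently for each orbit $\cU$. The selected set has a $J_1$-invariant law, and we let $\omega'$ be the induced barrier. Its density is at most $\varepsilon$.

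We claim that
\begin{equation}\label{bounded}
d(\bar o,\bar x)\le mD\qquad\text{for all }x\in V(\omega').
\end{equation}
Fix $\cU$. The points $0$ and $\sigma(a)\beta(x)$, for $a\in A$, lie in one part, and hence in one shell, with centre $z$ and radius $\rho$ say. Since $\sum_a\sigma(a)=0$, we have
\[
|\beta(x)|^2+|z|^2=\frac1p\sum_{a\in A}|\sigma(a)\beta(x)-z|^2\le\rho^2\le|z|^2+D.
\]
So $|\beta(x)|^2\le D$. Modulo $1-\zeta$, the coordinate of $\beta(x)$ at $[\bar W]$ is the signed number of members of $[\bar W]$ that separate $\bar o$ from $\bar x$. If $d(\bar o,\bar x)\le mD+1$, then there is at most one such member, and when there is one the coordinate is non-zero. In that case at most $D$ hyperplanes from each of the $m$ orbits separate $\bar o$ from $\bar x$. So $d(\bar o,\bar x)\ne mD+1$ for all $x\in V(\omega')$, and (\ref{bounded}) follows because $V(\omega')$ is connected. Since the hyperplanes of $X'$ embed in $\bar X$, this also proves the last assertion of the lemma.

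\smallskip\noindent\emph{Counting.} By (\ref{bounded}), the image of a path in $V(\omega')$ must move towards $\bar o$ about half of the time, and while doing so it has almost no freedom. To make this precise, take $\theta'=\theta(\omega)+\varepsilon$ and $C_1$ with $|V(\omega)\cap B(x,n)|\le C_1e^{\theta'n}$ for all $x$, $n$ and $\omega$. Let $\Delta$ bound the vertex degrees of $X$. Take $\ell>c+k$, and require $R>8\ell$.

Consider geodesics in $V(\omega\cup\omega')$ from a given vertex $x_0$, of length $n$ divisible by $\ell$. Let $x_i$ be the vertex at time $i\ell$. Call $i$ \emph{bad} if $d(x_i,Jo)\le2\ell$, and \emph{good} otherwise. There are at most $b=5(2n/R+1)$ bad indices. Given $x_i$ with $i$ bad, there are at most $\Delta^\ell$ choices for $x_{i+1}$.

Let $i$ be good. The image in $X'$ of the convex hull of $B(x_i,\ell)$ is convex and contains no apex, so it embeds as a convex subcomplex of $\bar X$. On this hull, distances in $X$ and $\bar X$ differ by at most $k$. The median $\bar z$ of $\bar o,\bar x_i,\bar x_{i+1}$ is the image of a vertex $z$ of the hull. Put $v_i=d(\bar x_i,\bar z)$ and $u_i=d(\bar z,\bar x_{i+1})$. Then
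\[
u_i+v_i\le\ell,\qquad u_i-v_i=d(\bar o,\bar x_{i+1})-d(\bar o,\bar x_i).
\]
By (\ref{bounded}), the sum of the $u_i$ over good $i$ is at most $(n+\ell b+mD)/2$. Now $\bar z$ lies at time $v_i$ on a geodesic from $\bar x_i$ to $\bar o$. So, given $x_i$, $u_i$ and $v_i$, the vertex $x_{i+1}$ is confined to a ball of radius $u_i+\delta+2k$ in $X$. As $x_{i+1}\in V(\omega)$, there are at most $C_2e^{\theta'u_i}$ choices for it, where $C_2=C_1e^{\theta'(\delta+2k)}$ does not depend on $\ell$ or $R$. The number of possible endpoints is therefore at most
\[
\bigl(C_2(\ell+1)^2\bigr)^{n/\ell}\,\Delta^{\ell b}\,e^{\theta'(n+\ell b+mD)/2}.
\]
Choosing first $\ell$ and then $R$ large, we obtain $\theta(\omega\cup\omega')\le\theta'/2+\varepsilon/2$.
\end{proof}

\begin{prop}\label{barrier}
There are barriers $\omega$ of arbitrarily small density for which $V(\omega)$ is always finite.
\end{prop}

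\begin{proof}
Suppose first that all hyperplanes of $X$ are finite. Start with the empty barrier and apply Lemma~\ref{halving} repeatedly, to obtain a barrier of density at most $\varepsilon$ and exponent less than $\varepsilon/2$. Take an $n$-deep subgroup $U$, and add each $U$-orbit of hyperplanes independently with probability $\varepsilon$. Call the resulting barrier $\omega$. A geodesic of length $n$ crosses $n$ different orbits, so $V(\omega)$ is infinite with probability at most a constant times $e^{\varepsilon n/2}(1-\varepsilon)^n$. This tends to $0$ as $n\to\infty$. Finally, for each $g\in G$ such that $V(g^{-1}\omega)$ is infinite, add all hyperplanes adjacent to $go$. This rule is equivariant, and afterwards the cell at $o$ is always finite. Each hyperplane is adjacent to $go$ for boundedly many $g$, so for large $n$ the density is at most $3\varepsilon$.

In general, apply Lemma~\ref{halving} once to the empty barrier, obtaining $\omega'$, $J$ and $\cW$. Let $U\le J$ be a special $1$-deep subgroup preserving every value of $\omega'$. Let $V$ be one of the finitely many possible cells $V(\omega')$. The group $U$ permutes the cells of $A\omega'$, so $Q=\stab_U(V)$ acts cocompactly on $V$. Thus $QA$ acts properly and cocompactly on the image of $V$ in $X(\cW)$, whose hyperplanes are finite. By the first paragraph there is a $Q$-invariant random set $\eta$ of hyperplanes crossing $V$, with finitely many values and arbitrarily small density, such that $V\cap V(\eta)$ is always finite.

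We extend $\eta$ to $X$ by the canonical retraction. Colour each edge by the $U$-orbit of its dual hyperplane; the edges at a vertex have different colours. For a colour $i$, let $\tau_i$ be the permutation of the vertices of $V$ which exchanges the ends of each edge of $V$ of colour $i$, and fixes all other vertices. If colours $i$ and $j$ occur on a square of $X$, then $\tau_i$ and $\tau_j$ commute, because $U$ is special and $V$ is convex. So we may define $f:X\to V$ by applying to $o$, in turn, the permutations given by the colours along any path from $o$ to $x$. This map is the identity on $V$. It either collapses all edges dual to a given hyperplane of $X$, or maps them all to edges dual to a single hyperplane of $V$. The permutations $\tau_i$ commute with $Q$. Hence $U_0=\{g\in U:f(go)\in Qo\}$ is a subgroup of finite index, and for each $g\in U_0$ there is $g'\in Q$ with $f\circ g=g'\circ f$.

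The pullback of $\eta$ under $f$ therefore contains $\eta$, has no greater density, and has a $U_0$-invariant law. As $U_0$ does not depend on $\eta$, the induced barrier can be given arbitrarily small density. Add to $\omega'$ one such independent barrier for each possible $V$.
\end{proof}

\begin{thm}\label{thin}
Let $(G,H,t)$ be admissible with $H\ne1$, let $S\subseteq G$ be finite, and let $\varepsilon>0$. There are a thin subgroup $K$ and a finite non-empty set $F\subseteq K\backslash G$ such that $|Fs\setminus F|\le\varepsilon|F|$ for all $s\in S$.
\end{thm}

\begin{proof}
There are finitely many pairs $(A,o)$, where $A\le H$ has order $p$ and $o$ is a vertex fixed by $A$. Take the union of independent barriers given by Proposition~\ref{barrier} for these pairs. Every $A$-invariant cell contains a vertex fixed by $A$. So, for every value $\omega$ of this barrier and every $A$, all $A$-invariant cells of $A\omega$ are finite.

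Fix a vertex $x$, and a normal subgroup $U$ of finite index preserving every value of the barrier. For $g\in G$ and $s\in S$, the probability that $gx$ and $gsx$ lie in different cells is at most $d(x,sx)$ times the density. So, if the density is small, some value $\omega$ separates $gx$ from $gsx$ for at most $\varepsilon|G:U|$ pairs $(Ug,s)$. For a cell $C$ of $\omega$, put $K_C=\stab_U(C)$ and $F_C=\{K_Cg:gx\in C\}$. As $C$ runs through representatives of the $U$-orbits of cells, the disjoint union of the sets $F_C$ maps bijectively onto $U\backslash G$. Hence some non-empty $F=F_C$ satisfies the required inequalities. The group $K=K_C$ acts cocompactly on $C$, so it is quasiconvex.

Suppose that $I=\bigcap_{a\in A}(ag)K(ag)^{-1}$ is infinite. The group $IA$ preserves $Ag\omega$. For each $a\in A$, the group $I$ stabilizes the cell $agC$ of $ag\omega$. So $IA$ has bounded orbits in $X(Ag\omega)$, and fixes a vertex there. That vertex is a cell of $Ag\omega$ which is invariant under $I$ and $A$, and so is infinite. But $g\omega$ is also a value of the barrier, a contradiction.
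\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $S$ be a finite generating set of $G_0$, let $t\in G_0$ be an involution, and enumerate $G_0$ as $g_1,g_2,\dots$. We use the same letters for the images of these elements in quotients. The triple $(G_0,1,t)$ is admissible, and one application of Proposition~\ref{merge} makes its second entry non-trivial. For $n=1,2,\dots$ we pass to an admissible quotient $(G_n,H_n,t)$ of the current triple $(G,H,t)$ in three steps.

\begin{enumerate}
\item By Proposition~\ref{merge}, arrange that $g_n\in H\cup HtH$.

\item The subgroup $\langle g_n\rangle$ is thin, since an element of odd order which normalizes an infinite cyclic group centralizes it. By Proposition~\ref{finite}, arrange that $g_n$ has finite order.

\item Take $K$ and $F$ from Theorem~\ref{thin} with $\varepsilon=1/n$, and make $K$ finite by Proposition~\ref{finite}. Let $\nu_n$ be the average, over $Kg\in F$, of the uniform probability measures on the finite images of the cosets $Kg$ in $G_n$. Then $\|\nu_ns-\nu_n\|_1\le2/n$ for all $s\in S$.
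\end{enumerate}

Let $G$ be the direct limit of the groups $G_n$, and let $H$ be the union of the images of the groups $H_n$. The group $G$ is infinite, since otherwise it would be finitely presented and so equal to some $G_n$. It is periodic by (ii). The estimates in (iii) survive when the measures are pushed forward to $G$, so $G$ is amenable by Reiter's criterion.

All the kernels are torsion-free. So the finite $p$-groups $H_n$ embed in $G$ and form an ascending chain with union $H$, and $t$ remains an involution. In particular $t\notin H$. If $gag^{-1}=b$ with $a,b\in H\setminus\{1\}$, then this relation holds in some $G_n$ with $a,b\in H_n$, and so $g\in H$. Thus $H$ is malnormal, and $G=H\cup HtH$ by (i). It follows that $G$ acts faithfully and sharply $2$-transitively on $\Omega=G/H$.

Finally, a non-trivial normal subgroup $N$ of the primitive group $G$ is transitive, so $G=NH$. Then $G/N$ is a $p$-group generated by elements of order at most $2$, and so is trivial. Hence $G$ is simple. \qed

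\section{Examples}\label{examples}

The free product $C_2*C_2*C_2$ satisfies the hypotheses of Theorem~\ref{main}. So for each odd prime $p$ there is a group as in the theorem that is generated by three involutions.

The triangle group $\langle x,y\mid x^2=y^3=(xy)^7=1\rangle$ is virtually a surface group, so it is cubulated, and it is generated by the conjugates of $x$. It has no non-trivial finite normal subgroup. Hence there is an infinite simple periodic amenable sharply $2$-transitive group that is generated by an involution and an element of order $3$.

For none of these groups do the fixed-point-free elements form a subgroup together with the identity, since such a subgroup would be normal. So Frobenius's Theorem fails for finitely generated periodic amenable groups, even when the action is $2$-transitive and the complement is a locally finite $p$-group.

In all our examples the involutions fix no point; in the usual terminology, the groups have characteristic $2$. We do not know whether an amenable sharply $2$-transitive group of characteristic other than $2$ must split.

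\end{document}
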